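# KPZ exponents and curvature without planarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study directed last passage percolation on the square lattice with diagonals, where geodesics can cross without meeting. When the diagonals carry a large fixed penalty, we prove that the limit shape is twice continuously differentiable with nonzero curvature. We also prove that passage times have variance of order $t^{2/3}$ and that height profiles are locally Brownian. No exact formula, explicit invariant measure or hypothesis on the limit shape is used.

## 1 Introduction

A path in $\mathbb Z^2$ moves in two ways. It can step along a line $\{t\}\times\mathbb Z$ in either direction, at cost $1$. It can also climb from $(t-1,y)$ to $(t,y+j)$, $j\in\{-1,0,1\}$, along an **edge** $e$ of **row** $t$, and collect the reward $\omega_e-B|j|$. The weights $\omega_e$ are i.i.d. with density $e^{-V}$ on $[0,\infty)$, where $V$ is convex and Lipschitz. Exponential weights are an example. Let $G(s,y;t,x)$ be the largest total weight of a path from $(s,y)$ to $(t,x)$.

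For $B=\infty$ this is a solid-on-solid ground state problem of the kind introduced by Huse and Henley [HH]. For finite $B$ the model is not planar. Two heavy diagonals can cross, so geodesics are not ordered and the quadrangle inequality fails. For $|\theta|<1$ set
$$h^\theta_t(x)=\max_y\,\big[\theta y+G(0,y;t,x)\big],\qquad \Lambda(\theta)=\lim_{t\to\infty}\mathbb E h^\theta_t(0)/t .$$

**Theorem 1.1 (Curvature).** *For every $\theta_0<1$ there is $B_0<\infty$ such that for all $B\in[B_0,\infty]$, the function $\Lambda$ is $C^2$ and $\Lambda''>0$ on $[-\theta_0,\theta_0]$.*

In the next two theorems $B\ge B_0$ is fixed and $|\theta|\le\theta_0$.

**Theorem 1.2 (Fluctuations).** *Let $v=\Lambda'(\theta)$, $\ell(v)=\Lambda(\theta)-\theta v$ and $G_t=G(0,\lfloor tv\rfloor;t,0)$. There are $c,C>0$ such that for all large $t$ and all $u>0$,*
$$ct^{2/3}\le \operatorname{Var}G_t\le Ct^{2/3},\qquad \mathbb P\big(|G_t-t\ell(v)|>ut^{1/3}\big)\le Ce^{-u^c}.$$

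Thus $\ell$ is the shape function. It is $C^2$, with $\ell''=-1/\Lambda''<0$.

**Theorem 1.3 (Brownian profiles).** *There is $\sigma(\theta)>0$ such that if $L\to\infty$ and $n/L^{3/2}\to\infty$, then*
$$y\mapsto L^{-1/2}\big(h_n^\theta(Ly)-h^\theta_n(0)-\theta Ly\big)$$
*converges in law, uniformly on compact sets, to $\sigma(\theta)$ times a two-sided Brownian motion.*

**Remark 1.4.**

1. The penalty $B$ does not grow with $t$, so crossings have positive density at every scale. We use that $B$ is large only in Proposition 3.2. We do not treat small $B$.
2. We do not prove convergence to the directed landscape or to the Tracy–Widom law. The theorems give the exponents and the two constants $\Lambda''$ and $\sigma^2$ with which such a limit would be normalized.

The directed landscape was constructed by Dauvergne, Ortmann and Virág [DOV] as the limit of Brownian last passage percolation, and is expected to be universal. Planarity enters their construction through the ordering of geodesics. Explicit stationary measures give another route to the exponents [CG, BCS, KSZ]. Without these, the usual starting point has been an unproved curvature assumption, going back to Newman [N]; see [ADH].

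For planar models there has been rapid progress. Differentiability of limit shapes was proved in continuous space by Bakhtin and Dow [BD], and on the lattice in [OAI, JRS]; [OAI] also proves strict convexity for exponential first passage percolation. As reported in [KSZ], preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang announce convergence to the directed landscape for planar models, in one case through Brownian limits of Busemann functions. A draft discussed in [S] announces uniform curvature in planar first passage percolation. We know these announcements only from those descriptions and use nothing from them. We know of no earlier proof of curvature, or of the order $t^{2/3}$, for a non-planar lattice passage time model.

The proof starts from translation invariance. We realize a unit translation by moving a lattice dislocation through the environment. This gives an exact integration by parts formula in the sense of Stein. Its kernel, the **bracket**, is a signed area located where two geodesics coalesce. Gaussian integration by parts has been used in solvable models for related purposes [GK, GQX].

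Bounds on the bracket give diffusive increments and a doubling property for $\Lambda''$. We then show that the bracket is asymptotically independent of macroscopic observables. This is a ratio limit theorem in the spirit of [K, GPS], and it uses barriers as in [BSS]. It follows that profiles are nearly Gaussian. Finally, Gaussian averages are smooth in the slope, and comparing scales transfers this smoothness to $\Lambda$.

### 1.1 Brief outline of the text

Section 2 contains preliminaries and Section 3 the integration by parts formula. Section 4 proves concentration and doubling. Sections 5 and 6 control the environment and the nearly optimal paths near a coalescence point. Section 7 proves that the bracket decouples, and Section 8 proves the theorems.

## 2 Preliminaries

We may enlarge $\theta_0$. Fix $\theta_1\in(\theta_0,1)$; all slopes lie in $[-\theta_1,\theta_1]$. Constants $c,C>0$ depend on $V,\theta_0,\theta_1$ and may change from line to line. We ignore rounding to integers. Write $\|X\|=\inf\{a:\mathbb Ee^{|X|/a}\le2\}$.

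The tail $\bar F(u)=\mathbb P(\omega\ge u)$ is log-concave, and for $u\ge0$
$$e^{-V(u)}\asymp \bar F(u)\asymp\bar F(u+1),\qquad \bar F(u+B-C)\le \epsilon_B\bar F(u),\quad \epsilon_B:=Ce^{-cB}. \tag{2.1}$$
So raising boundedly many weights by bounded amounts changes the density by a bounded factor.

We use Harris's inequality [H]: decreasing events of independent variables are positively correlated. We also use Prékopa's theorem [P]: marginals of log-concave functions are log-concave.

**Lemma 2.1.** *Let $\mathcal K$ be a convex decreasing event of positive probability. Let $\Gamma$ be a convex nondecreasing function of the weights with $\Gamma\le0$ on $\mathcal K$. For $0<w\le u$,*
$$\mathbb P(\Gamma>-w\mid\mathcal K)\le \frac wu\,\log\frac1{\mathbb P(\Gamma\le-u)}.$$

*Proof.* The function $a\mapsto\mathbb P(\Gamma\le-a\mid\mathcal K)$ is log-concave and equals $1$ at $0$. By Harris's inequality it is at least $\mathbb P(\Gamma\le-u)$ at $u$. In our applications all events are countable intersections of linear constraints, so the finite-dimensional theorems suffice. ∎

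The **solution** with data $f$ at time $s$ is $h_t(x)=\sup_y[f(y)+G(s,y;t,x)]$. It is $1$-Lipschitz in $x$. We call $h^\theta$ a **flat** solution. A maximizing path is a **geodesic**, and its starting position is an **exit point**. The **deficit** of a path ending at $(t,x)$ is $h_t(x)$ minus its value. Geodesics almost surely have unique edge sequences, so two geodesics of one solution that share a point agree below it. The model is invariant in law under reflection of space and of time.

Two paths whose endpoints are in opposite orders come within distance $1$ on some line. Hence, suppressing the times,
$$G(y,x')+G(y',x)\le G(y,x)+G(y',x')+C\qquad(y\le y',\ x\le x').\tag{2.2}$$

**Lemma 2.2.** *Let $x\le x'$ and let $h,h'$ be solutions in the same environment. Then $h(x')-h(x)\le h'(x')-h'(x)+C$ in each of the following cases.*

1. *An exit point $y$ of $h$ from $x'$ is at most an exit point $y'$ of $h'$ from $x$.*
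2. *$h=h^\theta$ and $h'=h^{\theta'}$ with $\theta<\theta'$.*

*Proof.* In case 1, $h(x')-h(x)\le G(y,x')-G(y,x)$ and $G(y',x')-G(y',x)\le h'(x')-h'(x)$. Apply (2.2). In case 2 it remains to consider $y>y'$. Then $h'(x')-h'(x)\ge\theta'(y-y')+G(y,x')-G(y',x)\ge h(x')-h(x)$. ∎

The sequence $\mathbb Eh^\theta_t(0)$ is superadditive, because the flat exit point for the last rows is independent of the earlier rows. A union bound over paths gives $\mathbb Eh_t^\theta(0)\le Ct$. So $\Lambda$ exists, is even and convex, and $\mathbb Eh^\theta_t(0)\le t\Lambda(\theta)$. Taking $t=1$ shows that $\Lambda(\theta)\to\infty$ as $\theta\to1$, uniformly in $B$. We enlarge $\theta_0$ so that $\Lambda(\theta_0)>\Lambda(0)$.

Let $\mu=\Lambda''$, viewed as a measure. For a solution of slope $\theta$ write $\bar h_t(x)=h_t(x)-\theta x-t\Lambda(\theta)$.

## 3 Integration by parts

In this section $h_0(y)$ is $\theta y$ plus a two-sided walk with independent symmetric steps $\xi_y=\pm b$. Here $b\ge0$ is small, and $b=0$ is the flat case. Fix $n$. Write $x\sim z$ if the geodesics to $(n,x)$ and $(n,z)$ share an edge, and let $t_p$ be the highest row in which they do.

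**Proposition 3.1.** *Let $S\subset\mathbb Z$ be finite. For distinct $x,z\in S$ there are random signed measures $K^s_{x,z}=K^s_{z,x}$ on $\mathbb R^S$, $0\le s\le n$, with the following properties.*

*Let $F$ be a $C^1$ function of the coordinates other than $x$. If $b>0$, assume that $F$ is unchanged by adding a constant to all coordinates. Put $\hat h(z)=h_n(z)$ for $z<x$ and $\hat h(z)=h_n(z+1)-\theta$ for $z>x$. Then*
$$\mathbb E\big[(\bar h_n(x+1)-\bar h_n(x))F(\hat h)\big]=\sum_{z\ne x}\operatorname{sgn}(z-x)\sum_s\mathbb E\int\partial_zF\,dK^s_{x,z}.\tag{3.1}$$
*Let $\Phi>0$ have a $2$-Lipschitz logarithm in the supremum norm. If $s\ge1$ and $\psi\ge0$ does not depend on rows $s,s+1$, then*
$$\mathbb E\Big[\psi\int\Phi\,d|K^s_{x,z}|\Big]\le C\,\mathbb E[\psi\,\Phi(h_n);\,t_p=s].\tag{3.2}$$
*Moreover $\mathbb E\int\Phi\,d|K^0_{x,z}|\le Cb^2\,\mathbb E\Phi(h_n)$.*

We apply this only when $F$ and $\nabla F$ are bounded on the profiles that occur, or when $F$ is a small exponential of one coordinate. For fixed $n$ the distance travelled by the relevant paths has exponential tails, so all sums below converge absolutely.

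*Proof.* **Step 1: Two sweeps.** For a profile $f$ on $\mathbb Z$ define
$$S_kf(y)=f(y)\ \ (y<k),\qquad S_kf(y)=f(y+1)-\theta\ \ (y\ge k).$$
The profiles $S_kf$ and $S_{k+1}f$ differ only at $k$. Moving that coordinate linearly, for $k$ from $-\infty$ to $\infty$, gives a curve from $f(\cdot+1)-\theta$ to $f$. We call it the **sweep** of $f$.

For a profile $U$ on line $s$, let $\Psi_z(U)$ be the best value at $(n,z)$ of a path that starts on line $s$ with value $U$ and does not move along that line. Let $\alpha=F(\Psi)\,d\Psi_x$, and let $I_s$ be the expected integral of $\alpha$ along the sweep of $h_s$. Then $-I_n$ is the left side of (3.1).

A second curve has the same endpoints as the sweep of $h_s$. Delete from row $s$ the three edges leaving site $k$, and shift the edges on their right by one. Let $U_k$ be the profile on line $s$ that this row produces from $S_kh_{s-1}$. To pass from $U_k$ to $U_{k+1}$, lower coordinate $k$ on line $s-1$ to $-\infty$, replace its three weights, and raise it to its new value.

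In each half of this move the row is i.i.d. and independent of everything else. With a fixed row, going through $-\infty$ would not change the integral. So the expected integral of $\alpha$ along the second curve is $I_{s-1}$.

Join $U_k$ to $S_kh_s$ by a curve, the **rung** $k$, to be specified below. The rungs cancel in the sum over $k$, so
$$I_s-I_{s-1}=\sum_k\mathbb E\oint_{\mathcal C_k}\alpha,\qquad \mathcal C_k:\ U_k\to S_kh_s\to S_{k+1}h_s\to U_{k+1}\to U_k .$$
We fill each loop by a surface. Let $K^s_{x,z}$, for $x<z$, be the image under $\Psi$ of $d\Psi_x\wedge d\Psi_z$ on these surfaces. By Stokes' theorem, (3.1) holds once $I_0$ is put in the same form.

**Step 2: The loops.** Each profile on $\mathcal C_k$ is determined by its values $O_j$ at the sites $|j-k|\le5$, which we call **ports**. Outside this window it is the maximum of a fixed profile and the cone issuing from the nearest port. Hence $\Psi_z$ is a maximum of a constant and terms $O_j+\text{const}$.

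Call a diagonal **active** if $\omega_e\ge B-10$. An inactive diagonal is dominated by the vertical edge with the same source. If an active diagonal has its source within $2$ of $k$, let rung $k$ be the linear interpolation of the ports within distance $3$ of $k$.

Otherwise let $A(y)$ be the best value of an edge of row $s$ landing at $y$, ignoring inactive diagonals. Rung $k$ then first restores the deleted horizontal step, changing its two costs linearly. It then raises the value at the deleted site from $-\infty$ to $A(k)$.

In all cases $\mathcal C_k$ is a polygon in port space with boundedly many sides. If one of its rungs is of the first kind, fill it by the cone from a vertex.

Otherwise call the cell $(s,k)$ **clean**, and put
$$X=\max_{y\le k}\,[A(y)-(k-y)],\qquad Y=\max_{y>k}\,[A(y)-(y-k-1)]-\theta .$$
Let $X',Y'$ be the same maxima without $y=k$ and $y=k+1$ respectively. Profiles on the loop are now described by three numbers: the value carried from $k$ to the left, the value at $k$, and the value carried to the right. Define
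$$\phi_\lambda(X,Y)=\big(\max(X,Y-\lambda(1-\theta)),\ \max(Y,X-\lambda(1+\theta))\big),\qquad (P,Q)=\phi_1(X,Y).$$
The four parts of the loop are as follows.

- The side from $U_{k+1}$ to $U_k$ lies on the diagonal of $\mathbb R^3$.
- The sweep goes from $(P,Q,Q)$ to $(P,P,Q)$.
- Rung $k$ is $(p,q,q)$, where $(p,q)$ runs through $\phi_\lambda(X',Y)$, $0\le\lambda\le1$, and then through $\phi_1(X'',Y)$, $X'\le X''\le X$.
- Rung $k+1$ is $(p,p,q)$, where $(p,q)$ runs through $\phi_\lambda(X,Y')$ and then through $\phi_1(X,Y'')$, $Y'\le Y''\le Y$.

If $X\ge Y$, the loop bounds the union of
$$T_1=\{(X,p,q):Q\le q\le p\le X\},\qquad T_2=\{(p,q,q):X'\vee Y\le p\le X,\ Y\vee(p-1-\theta)\le q\le p\}.$$
If $X<Y$, it bounds the union of
$$T_1'=\{(p,q,Y):P\le p\le q\le Y\},\qquad T_2'=\{(p,p,q):X\vee Y'\le q\le Y,\ X\vee(q-1+\theta)\le p\le q\}.$$
All four pieces are oriented counterclockwise in $(p,q)$. So for $x<z$ the form $d\Psi_x\wedge d\Psi_z$ equals $dp\,dq$ where $x$ uses $p$ and $z$ uses $q$. It equals $-dp\,dq$ in the reverse case, and vanishes otherwise.

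**Step 3: Proof of (3.2).** Call an edge of row $s$ **near** if its source is within $3$ of $k$. Let $H_0$ be the value of $h_s(k)$ when the near weights are set to $0$. On the filling, the ports differ from each other by at most $C$. Their level $H$ is at least $H_0-C$. Either $H\le H_0+C$, or some near edge has reward at least $u-C$, where $u=H-h_{s-1}(k)$.

The form vanishes unless $x$ and $z$ use different ports $i,j$. Use $H=O_i$ and $o=O_i-O_j\in[-C,C]$ as coordinates; they cover the plane with bounded multiplicity. Let $e,e'$ be the edges of row $s+1$ used by $x,z$. Fix large constants $C_1,C_2$ and modify the true environment as follows.

(a) Reset the near weights to values in $[0,1]$.

(b) If $H\le H_0+C$ and $H_0$ is attained by an edge that is not near, raise that edge by $C_1$. Otherwise give the vertical edge at $k$ the weight $u+C_1$.

(c) Raise $e$ and $e'$ by amounts within $C$ of $C_2$. Choose their difference so that the comparison between $e$ and $e'$ is the same as at the given point of the filling. This difference is $o$ plus a bounded integer. Omit this step if $s=n$.

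The new profile on line $s$ is within a constant of the profile on the filling. By (c), $x$ and $z$ now use $e$ and $e'$. By (b), both use the raised edge in row $s$. So $t_p=s$, and $\Phi$ changes by a bounded factor.

The new geodesics determine the three raised edges. They also determine $k$ up to bounded ambiguity, since $k$ is within $C$ of one of these edges. Indeed, a raised edge far from $k$ is reached through two different ports only if $e$ or $e'$ is close to $k$.

For given $(H,o)$, the event that this modification succeeds does not depend on the near weights. In the first case of (b), $H$ ranges over a bounded interval. In the second, the near weights reach the level $H$ with probability at most $Ce^{-V(u+C_1)}$ by (2.1). Integrating over $H$ and $o$, and summing over $k$, proves (3.2). By (2.1), the same argument gains a factor $\epsilon_B$ for the cells that are not clean.

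**Step 4: The initial line.** If $b=0$ the sweep of $h_0$ is constant, and $K^0=0$. If $b>0$, let $R_k$ be obtained from $S_kh_0$ by lowering all coordinates $y\ge k$ by $\xi_k$. This is the walk with the step $\xi_k$ deleted. Swapping $\xi_k$ and $\xi_{k+1}$ swaps $R_k$ and $R_{k+1}$, so $\alpha$ has expected integral zero along the segment between them.

The segment from $R_k$ to $S_kh_0$ contributes nothing as $k\to\infty$. As $k\to-\infty$ it contributes $\xi_kF$, whose mean tends to zero. Hence $I_0$ is the expected sum of the integrals around the loops $S_kh_0\to S_{k+1}h_0\to R_{k+1}\to R_k\to S_kh_0$.

Take as coordinates the value $p$ at $k$ and the shift $q$ of the sites right of $k$. Each loop is then a counterclockwise triangle of area $b^2/2$, all of whose profiles are within $3b$ of $h_0$. Use these triangles to define $K^0$.

Triangle $k$ contributes only if a path to $x$ or $z$ whose first edge leaves $k$ has deficit at most $6b$. Raising that edge by $1$ makes $k$ the exit point. This gives the bound on $K^0$. ∎

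The **bracket** $K_{x,z}$ is the total mass of $\sum_sK^s_{x,z}$.

**Proposition 3.2.** *There is $B_0$ such that for $B\ge B_0$ the following holds for all $n$ and $x<z$. If $b=0$, then $\mathbb EK_{x,z}\ge c\,\mathbb P(x\sim z)$. For a suitable small $b>0$, $\mathbb EK_{x,z}\ge c$.*

*Proof.* Say that the two geodesics have a **contact** if, in some row, they use different edges with sources within $2$ of each other, one of which is a diagonal. Without a contact they keep their order until they coalesce, since changing order along a line forces a common point.

At a contact the geodesics use different ports. The diagonal is active, so given the other weights, the two port values have joint density at most $\epsilon_Be^{-V(u+C_1)}$. The modification in Step 3 therefore gives
$$\mathbb P(\text{contact})\le C\epsilon_B\,\mathbb P(x\sim z).$$
A negative contribution from a clean cell is turned by that modification into a coalescence in reversed order, which requires a contact. So the expected mass from such contributions, and from cells that are not clean, is at most $C\epsilon_B\mathbb P(x\sim z)$.

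Now suppose that the geodesics coalesce in row $s$, and that their edges $e,e'$ in row $s+1$ leave from $y_1<y_2$. If $s=n$ take $y_1=x$, $y_2=z$. The common edge is a diagonal with probability at most $C\epsilon_B\mathbb P(x\sim z)$, as one sees by moving its reward to the vertical edge at its landing point. So assume it is vertical, at position $y$. Choose a cell and a piece by the rule
$$(k,T)=(y_1,T_1)\ \text{ if } y\le y_1,\qquad (y,T_2)\ \text{ if }y_1<y\le y_2,\qquad (y_2,T_1')\ \text{ if } y>y_2 .$$
The event is decreasing in the near diagonals. At the cost of a constant factor we may therefore assume that the cell is clean.

Let $0\le o\le(1-\theta_1)/2$. Raise the common edge by $C_1$, and raise $e,e'$ by $C_2$. Raise by an extra $o$ the one of $e,e'$ that uses the smaller coordinate in $T$. The piece $T$ now contains a segment of length at least $c$ with $|p-q|=o$, on which $x$ uses $p$ and $z$ uses $q$. Integrating over $o$, the positive contributions have expectation at least $c\,\mathbb P(x\sim z)$. This proves the claim for $b=0$.

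Let $b>0$. The expected number of initial sites with deficit in $(0,6b]$ is at most $Cb$. To see this, raise the first edge by any amount in $[1/2,1]$. When there is no such site, $K^0$ has mass $b^2/2$ times the sign of the difference of the two exit points. Thus
$$\mathbb EK_{x,z}\ge c\,\mathbb P(x\sim z)+\tfrac12b^2\,\mathbb P(x\not\sim z)-C\epsilon_Bb^2-Cb^3 .\qquad∎$$

From now on $B\ge B_0$.

**Corollary 3.3.** *(i) Uniformly in $n$, $\mathbb P(|\bar h_n(L)-\bar h_n(0)|>u\sqrt L)\le Ce^{-cu^2}$. The same holds for the oscillation on $[0,L]$, and for $0<\eta\le1$,*
$$\big\|\sup_y\,(|\bar h_n(y)-\bar h_n(0)|-\eta|y|)\big\|\le C/\eta .$$
*(ii) For each slope $\theta$ there is random data $h_0^*$, independent of the weights, with stationary increments of mean $\theta$, which satisfies (i). Its solution satisfies $\mathbb E[h^*_t(0)-h^*_0(0)]=t\Lambda(\theta)$, and $\operatorname{Var}(h_0^*(L)-h_0^*(0))\ge cL$ for large $L$.*

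*Proof.* Take $F=\exp(\lambda(\Psi_L-\Psi_0))$ and sum (3.1) over $0<x<L$. With $D=\bar h_n(L+1)-\bar h_n(0)$ we get
$$|\mathbb EDe^{\lambda D}|\le C(1+|\lambda|L)\,\mathbb Ee^{\lambda D}\qquad(|\lambda|\le1).$$
Since $|D|\le2(L+1)$, the tail bound follows. Chaining gives the rest of (i).

For (ii) take $b>0$ and $F=\Psi_L-\Psi_0$. Proposition 3.2 gives $\mathbb ED^2\ge cL-C\sqrt L$. Let $h_0^*$ be a weak limit point of $h_n-h_n(0)$, with $n$ uniform in $\{1,\dots,N\}$. The last bound in (i) lets us pass to the limit.

It remains to check that $\mathbb Eh_n(0)/n\to\Lambda(\theta)$. Jensen's inequality gives the lower bound. For the upper bound, $\mathbb Eh_n(0)\le\mathbb E\max_\pm h_n^{\theta\pm\eta}(0)+C/\eta$, and the Poincaré inequality for the weights gives $\operatorname{Var}h_n^{\theta\pm\eta}(0)\le Cn$. ∎

## 4 Concentration and doubling

Fix a slope $\theta$ and $v\in\partial\Lambda(\theta)$. The **centered weight** $W$ of a path from $(s,y)$ to $(t,x)$ is its weight minus $(t-s)\Lambda(\theta)+\theta(x-y)$. Write $W(s,y;t,x)$ for the maximum. Unless stated otherwise, positions are measured in the sheared coordinate $x+tv$, in which geodesics are vertical on average.

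If $\theta\pm\eta$ lie in an interval $I$, then comparison with these two slopes gives the **envelope**
$$W(0,y;t,x)\le \max_\pm\bar h_t^{\theta\pm\eta}(x)+\eta t\mu(I)-\eta|y-x| .\tag{4.1}$$
All intervals of slopes below are closed, short, and close to $[-\theta_0,\theta_0]$. We write $aI$ for the concentric dilate of $I$, and $\tau(I)=1/(|I|^2\mu(I))$.

**Lemma 4.1.** *If $\theta\in\frac12I$, then $\|\bar h^\theta_t(0)\|\le C\big(|I|^{-1}+\sqrt{t\mu(I)}\big)$.*

*Proof.* By shrinking $I$ around $\theta$ we may assume $t\le\tau(I)$. For any $\theta$ inside $I$ let $A(\theta)=\|\bar h_t^\theta(0)\|$, which is bounded for fixed $t$. Let $\eta$ be half the distance from $\theta$ to $\partial I$, and put
$$A^*=|I|^{-1}+\max\{A(\theta),A(\theta\pm\eta)\}.$$
By (4.1), paths from $y$ to $x$ have deficit at least $\eta|y-x|-\Xi_x$, where $\|\Xi_x\|\le CA^*$.

Let $N$ be the number of $x>0$ with $x\sim0$. Suppose that one of them exceeds $u$. By (2.2), some point at or left of the exit point from $0$ starts a path to $u$ with deficit at most $C$. Hence $\|N\|\le R:=CA^*/\eta$.

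Apply (3.1) with $F=e^{\lambda\Psi_0}$ and sum over $x>0$. Distant heights are asymptotically independent of $h_t(0)$, and $|h_t(1)-h_t(0)|\le1$. Let $g$ be the log moment generating function of $h_t(0)-\mathbb Eh_t(0)$, and $\mathbb E_\lambda$ the tilted expectation. By (3.2),
$$|g'(\lambda)|\le C+C|\lambda|\,\mathbb E_\lambda N\le C+C|\lambda|R\,(1+\lambda g'(\lambda)).$$
The last step is the entropy inequality. For $|\lambda|\le c/\sqrt R$ this gives $|g'|\le C\sqrt R$. So for every $\epsilon>0$,
$$\|h_t(0)-\mathbb Eh_t(0)\|\le C\sqrt R\le \epsilon A^*+C_\epsilon/\eta .$$

To bound the mean, use $h^*$. Deficits are nonnegative, so they are also at least $\epsilon(\eta|y-x|-\Xi_x)$. Therefore
$$0\le-\mathbb E\bar h^\theta_t(x)\le \mathbb E\sup_y\big[\bar h_0^*(y)-\bar h_0^*(x)-\epsilon\eta|y-x|\big]+C\epsilon A^*\le C_\epsilon/\eta+C\epsilon A^*.$$
Thus $\eta A(\theta)\le C_\epsilon+C\epsilon\,\eta A^*$. The distance to $\partial I$ drops by at most a factor $2$ from $\theta$ to $\theta\pm\eta$. Taking the supremum over $\theta$, with $\epsilon$ small, gives $\eta A(\theta)\le C$. ∎

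**Lemma 4.2.** *If $\mu(I)>0$ and $\theta\in I$, there is $t\le C\tau(I)$ with $\operatorname{Var}h_t^\theta(0)\ge c|I|^{-2}$. If $\mu(6I)\le A_0\mu(I)$, we may also take $t\ge\tau(I)$, with constants depending on $A_0$.*

*Proof.* Suppose $\mu(6I)>96\mu(I)$. Then $6I$ contains an interval $I'$ of half the length of $I$ with $\mu(I')\ge8\mu(I)$, and so $\tau(I')\le\tau(I)$. Since $\mu$ is finite, repeating this step ends at an interval $I^*=[\theta',\theta'']\subset CI$ of length $\xi\le|I|$ with $\mu(6I^*)\le96\mu(I^*)$. For the second claim take $I^*=I$.

Let $t=A\tau(I^*)$ with $A$ large, and use unsheared positions. The flat solutions with slopes in $3I^*$ fluctuate by $O(\sqrt A/\xi)$, where $O$ refers to bounds in probability. Let $y'=t\Lambda'(\theta'-)$ and $y''=t\Lambda'(\theta''+)$, so that $y''-y'=A\xi^{-2}$. The exit point from $0$ of the flat solution with slope $\theta''+\xi$ is at least
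$$\xi^{-1}\big(h_t^{\theta''+\xi}(0)-h_t^{\theta''}(0)\big)\ge y''-O(\sqrt A\,\xi^{-2}).$$

Now take $h^*$ with slope $\theta'-\xi$. For the flat solution with this slope, comparison with the slope $\theta'$ shows that paths from $y$ have deficit at least $\xi(y-y')-O(\sqrt A/\xi)$. Its exit point is within $O(A\xi^{-2})$ of $y'$. By Corollary 3.3(i), the exit point of $h^*$ from $0$ is therefore at most $y'+O(\sqrt A\,\xi^{-2})$.

Let $L=\epsilon|I|^{-2}$. For large $A$, the exit point of $h^*$ from $L$ is left of the flat exit point from $0$ with probability close to $1$. By Lemma 2.2 and Corollary 3.3(ii), with probability at least $c$,
$$h_t^{\theta''+\xi}(L)-h_t^{\theta''+\xi}(0)\ge(\theta'-\xi)L+c\sqrt L .$$
By Lemma 2.2, changing the slope to $\theta$ changes this increment by at most $C|I|L+C$ in $L^1$. For small $\epsilon$ this is much less than $\sqrt L$. So the increment of $h^\theta_t$ has variance at least $cL$, and the claim follows. ∎

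Suppose that $\theta$ is the center of $I$, $r=|I|^{-2}$, $t\le C\tau(I)$ and $\operatorname{Var}h^\theta_t(0)\ge cr$. Since $\mathbb E\bar h_t\le0$, Lemma 4.1 gives $\bar h_t(0)\le-c\sqrt r$ with probability at least $c$. Corollary 3.3 extends this to an interval of length $cr$, with a smaller $c$. By Harris's inequality,
$$\mathbb P\big(\bar h_t\le-c\sqrt r\text{ on }[-Ar,Ar]\big)\ge e^{-CA}\qquad(A\ge1).\tag{4.2}$$

**Proposition 4.3.** *We have $0<\mu(3I)\le C\mu(I)$.*

*Proof.* Suppose $\mu(3I)>0$. Let $\theta$ be the center of $I$ and $r=|I|^{-2}$. Let $t\le C\tau(3I)$ be given by Lemma 4.2 for $3I$. We show that $t\le n\le\tau(I)$ forces $n\le Ct$, which proves the inequality. The argument is a block version of the variance bounds in [WA, NP].

For any duration at most $n$, (4.1) and Lemma 4.1 give
$$W(\cdot,y;\cdot,x)\le Y_\epsilon\sqrt r+\frac{\epsilon|x|}{\sqrt r}-\frac{|x-y|}{4\sqrt r},\qquad \|Y_\epsilon\|\le C_\epsilon .\tag{4.3}$$
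Consider a run of $k$ consecutive blocks of $t$ rows. Require the event in (4.2) for every block. Also require (4.3) with bounded $Y_\epsilon$, for every block with $\epsilon=1/(100k)$ and for the whole run with $\epsilon=1/100$. These events are decreasing, so they hold together with probability $c(k,A)>0$.

A path that is in $[-Ar,Ar]$ at the end of every block has $W\le-ck\sqrt r$. If $A$ is large in terms of $k$, summing (4.3) over the blocks shows that every other path to $x$ has $W\le-ck\sqrt r+|x|/(4\sqrt r)$. Average this with (4.3) for the run, using weights $1/4$ and $3/4$. Across the run we get
$$W(\cdot,y;\cdot,x)\le(C-ck)\sqrt r+\frac{|x|}{4\sqrt r}-\frac{|y|}{100\sqrt r}.$$

The rows below the run are controlled by Lemma 4.1 and Corollary 3.3, and the rows above it by (4.3). So on this event $\mathbb E[\bar h_n(0)\mid\text{run}]\le(C-ck)\sqrt r$, while $\mathbb E\bar h_n(0)\ge-C\sqrt r$. For a fixed large $k$, the conditional expectation thus has variance at least $cr$. Disjoint runs are independent, so
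$$Cr\ge\operatorname{Var}h_n(0)\ge cr\lfloor n/(kt)\rfloor .$$
This proves the inequality. Positivity follows, since $\mu([-\theta_0,\theta_0])>0$. ∎

So $\mu$ is a doubling measure. In particular $\Lambda$ is $C^1$, adjacent intervals of equal length have comparable mass, and $cA^c\le\mu(AI)/\mu(I)\le CA^C$ for $A\ge1$.

## 5 Regular points

Fix a slope $\rho$, and center and shear with respect to it. All estimates are uniform in $\rho$. For $r\ge r_0$ define the time scale
$$T(r)=r\big/\mu([\rho-r^{-1/2},\rho+r^{-1/2}]).$$
Then $A\le T(Ar)/T(r)\le CA^C$ for $A\ge1$. The **distance** between two points is the larger of their spatial distance and $T^{-1}$ of their time difference.

**Lemma 5.1.** *Let $2\le P\le R^c$ and $T(R)/4\le t\le T(R)$. Let $h^\pm$ be the flat solutions with slopes $\rho\pm P^C/\sqrt R$. Outside an event of probability $Ce^{-P}$ the following holds.*

*Let $f$ be a point source in $[-PR,PR]$, or data with $|\bar f(y)-\bar f(0)|\le P(\sqrt R+|y|/\sqrt R)$ for all $y$. Then on $[-PR,PR]$ the increments of its solution at time $t$ lie between those of $h^-_t$ and $h^+_t$, up to $C$. For a point source, the bound by $h^+$ needs only the left endpoint to be in $[-PR,PR]$, and the bound by $h^-$ only the right one.*

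*Proof.* By (4.1) with $\eta=4P/\sqrt R$ and Lemma 4.1, the exit points of $f$ from $[-PR,PR]$ lie within $P^{C_1}R$ of $0$.

Now let $\eta=P^{C}/(2\sqrt R)$ and $w=t\mu([\rho,\rho+\eta])$. By doubling, $w\ge cP^{cC}R$. The exit point of $h^+$ from $x$ is at least $\eta^{-1}(h_t^{\rho+2\eta}(x)-h_t^{\rho+\eta}(x))$ in unsheared positions. By Lemma 4.1 and Corollary 3.3, in sheared positions this exceeds $w/2$ for all $|x|\le PR$, if $C$ is large. The same argument applies to $h^-$. Apply Lemma 2.2. ∎

The following setting is fixed until the end of Section 7. Let $L$ be large, and put
$$J=\log L,\qquad M=\exp(J^{1/4}).$$
A quantity is **negligible** if it is $O(J^{-A})$ for every $A$. Let $h=h^\rho$ and $n\in[L^{C_0},L^{2C_0}]$, where $L^{C_0}\ge T(L^2)$ for all slopes.

Take $x<z$ in $[0,L]$ with $z-x\ge L/M$. Let $\gamma_x,\gamma_z$ be the geodesics to $(n,x)$ and $(n,z)$, and let $p$ be their coalescence point, at time $t_p$. We write $\gamma(t)$ for the position at which $\gamma$ lands on line $t$. Put $a^x_t(y)=W(t,y;n,x)$, and define $a^z$ likewise. Let $g^\pm$ be the time-reversed flat solutions started at time $n$ with slopes $\rho\pm M^2/\sqrt L$, each centered at its own slope.

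We fix a small $\varepsilon>0$. Constants $C$ that multiply $\varepsilon$ in an exponent, or that appear as exponents of $Q$, do not depend on $\varepsilon$.

**Definition 5.2.** A point $q$ is **$(Q,d)$-regular** if the following holds for every point $q'=(t,y)$ and every $r\ge r_0$, with
$$D=\max\{r/d,\ d/r,\ \operatorname{dist}(q,q')/d\},\qquad\beta=QD^\varepsilon\sqrt r .$$

**(R1)** The oscillation on $[y-r,y+r]$ of $\bar h_t$ if $t\le t_q$, and of $g_t^\pm$ if $t\ge t_q$, is at most $\beta$.

**(R2)** For $t-T(r)\le s\le t$, we have $W(s,y';t,y)\le\beta-|y-y'|/\sqrt r$ for all $y'$, and $\max_{y'}W(s,y';t,y)\ge-\beta$. The same holds with time reversed.

These bounds also control time increments. Suppose that a profile obeys (R1) at time $s$ and that (R2) holds. The oscillation over a distance $ur$, $u\ge1$, grows at most like $u^{0.6}$, and the maximizer in (R2) is within $2\beta\sqrt r$ of $y$. So the solution satisfies
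$$|\bar h_t(y)-\bar h_s(y)|\le (QD^{\varepsilon})^C\sqrt r\qquad(0\le t-s\le T(r)).\tag{5.1}$$

It is enough to verify regularity on dyadic time intervals, with a smaller exponent $\varepsilon'$ and a doubled displacement penalty in (R2). Indeed, any time interval splits into dyadic ones, boundedly many of each length. We may take these intervals not to touch $t_q$, except for single rows.

Add the bounds along this decomposition. The terms $\beta$ are summable, and the spare half of the penalty absorbs their dependence on position. For the lower bound in (R2), concatenate maximizers. For (R1) at other times, use (5.1). This replaces $Q$ by $Q^C$ and $\varepsilon'$ by $C\varepsilon'$.

Each dyadic bound has an exponential tail, by (4.1), Lemma 4.1 and Corollary 3.3. There are $D^C$ dyadic boxes at level $D$. So a fixed point is $(Q,d)$-regular with probability at least $1-Ce^{-Q^c}$.

Let $\mathcal G$ be the event that (R1) and (R2) hold on all lines $0\le t\le n$ with $\beta=\sqrt r\log^C(L+r+|y|)$. We also include in $\mathcal G$ the time-reversed conclusion of Lemma 5.1 for the sources $x$ and $z$, in the following form. If $n-t\ge T(L/M^2)$ and $y_0$ is within $J^CT^{-1}(n-t)$ of $x$, then for all $y$,
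$$a^x_t(y)-a^x_t(y_0)\le\max_\pm|g^\pm_t(y)-g^\pm_t(y_0)|+M^2|y-y_0|/\sqrt L+C.\tag{5.2}$$
The same is required for $z$. By a union bound, $\mathbb P(\mathcal G^c)\le e^{-J^2}$.

On $\mathcal G$, consider a path to $x$ or $z$ with deficit at most $\sqrt r$, where $r\le L^C$. Compare the weight of a segment with the increment of $\bar h$, using (5.1) and (R2). We get that
$$\text{over any time }T(r)\text{ the path moves by at most }J^Cr\text{ and has }|W|\le J^C\sqrt r .\tag{5.3}$$
For larger $r$ the same holds with $\log r$ in place of $J$. In particular, $\gamma_x$ and $\gamma_z$ are more than $L/(2M)$ apart on the times within $T(L/M^2)$ of $n$.

The point $p$ is random, so we need regularity at all points at once. Let $d_j=T^{-1}(2^j)$ and $j_0=\log_2T(L)$.

**Lemma 5.3.** *For each $\epsilon>0$ there is $Q$ with the following property. Let $\sqrt J\le N\le cJ$. Outside an event of negligible probability, every point within distance $LM$ of $(n,x)$ is $(Q,d_j)$-regular for all but $\epsilon N$ of the indices $j\in[j_0-2N,j_0-N]$.*

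*Proof.* On $\mathcal G$ it suffices to consider a net of $e^{CN}$ points, at resolution $d_{j_0-3N}$. Fix a point $q$ of the net, and anchor the dyadic times at $t_q$. We treat the times below $t_q$. The times above are symmetric, since the slopes of $g^\pm$ differ from $\rho$ by much less than $r^{-1/2}$ at the scales used.

Let $\mathcal X_{j,m}$ be the event that the dyadic bounds hold with $\beta=2^{\varepsilon'm}\sqrt r$ on the following boxes. The scales are $r=d_i$ with $|i-j|\le m$. The positions are within $d_{j+m}$ of $q$. The times are in $t_q-2^{j-m}\{1,\dots,4^m\}$.

On $\mathcal G$ this event holds for all $m\ge C\log J$. If it holds for all $m\ge m_0$, then $q$ is $(Q,d_j)$-regular on this side, with $Q=Q(m_0)$.

Otherwise take the largest $m$ for which $\mathcal X_{j,m}$ fails. The events $\mathcal X_{j,m'}$, $m'\ge2m$, then show that $h$ at time $t_q-2^{j+2m}$ satisfies the hypothesis of Lemma 5.1, with $R=d_{j+2m}$ and $P=C2^{2\varepsilon'm}$. Let $\mathcal A_{j,m}$ be the event that this hypothesis holds and $\mathcal X_{j,m}$ fails.

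We have $d_{j+m}/R\le 2^{-cm}$. For small $\varepsilon'$, the tilt $P^C/\sqrt R$ is therefore less than $d_{j+m}^{-1/2}$. By Lemma 5.1, given the rows below $t_q-2^{j+2m}$, the event $\mathcal A_{j,m}$ has probability at most $\exp(-2^{cm})$. It is determined by the rows below $t_q-2^{j-m}$.

Along each residue class of $j$ modulo $3m$, the indicators are thus dominated by independent ones. So $\mathcal A_{j,m}$ occurs for more than $\epsilon N/(10m^2)$ indices with probability at most
$$3m\,2^N\exp(-c\,2^{cm}\epsilon N/m^3).$$
For large $m_0$, the sum over $m\ge m_0$ beats the size of the net. ∎

## 6 Nearly optimal paths

**Lemma 6.1.** *Assume $\mathcal G$, and let $p$ be $(Q,d)$-regular with $d\le L/M^{10}$. Let $R\ge d$ and $Q'=(Q(R/d)^\varepsilon)^C$. Consider a path to $x$ or $z$ with deficit at most $\sqrt R$ that comes within distance $R$ of $p$. On the times within $T(R)$ of $t_p$, it stays within $Q'R$ of $p$, and each of its segments has $|W|\le Q'\sqrt R$.*

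*Proof.* For $R\ge dM$ this is (5.3). Otherwise measure positions from $p$. By (R1), (R2) and (5.2),
$$\bar h_{t_p-T(R)}(y)-\bar h(p)\quad\text{and}\quad a^x_{t_p+T(R)}(y)-a^x(p)\quad\text{are at most}\quad Q'\sqrt R+|y|/(4\sqrt R).$$
The optimal value is $\bar h(p)+a^x(p)$. Suppose the path reaches distance $u$ from $p$. Cut it there and at $t_p$, and apply (R2) to the pieces. Its middle part has weight at most $Q'\sqrt R(1+u/R)^\varepsilon-(u-R)/\sqrt R$.

This bounds $u$, and it bounds the weight of the middle part from below. Segments are bounded above by (R2), and hence below by taking complements. ∎

**Lemma 6.2 (Barriers).** *Let $A\ge C$ and $r\ge A^C$. There is a decreasing event of probability at least $\exp(-A^C)$ on which the following holds. Consider any path in the time interval $[-T(Ar),T(Ar)]$ whose upper endpoint is in $[-Ar,Ar]$. If its duration is at least $T(r/A)$ or its displacement is at least $r/A$, then $W\le-A\sqrt r$.*

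*Proof.* Let $r'=r/A^{16}$. Require the upper bounds in (R2) around the origin, at scale $r$, with bounded $Q$. Cut the time interval into blocks of duration comparable to $T(r')$, as given by Lemma 4.2. Require the event in (4.2) for each block, at scale $r'$, on the window $[-A^4r,A^4r]$. Harris's inequality gives the probability bound.

By (R2), the claim holds for paths that leave this window. It also holds for paths of duration at most $T(r/A^6)$ and displacement at least $r/A$. Every other path in question crosses at least $cA^{10}$ whole blocks and loses $c\sqrt{r'}$ in each. Its two end pieces gain at most $CA\sqrt{r'}$. ∎

We will use barriers as follows. Fix a **skeleton**, meaning one or two paths together with their weights. Saying that these paths are optimal is a convex decreasing condition on the other weights. The conclusion of Lemma 6.2, restricted to paths that avoid the skeleton, is a decreasing event in those weights with at least the stated probability. So Harris's inequality and Lemma 2.1 both apply.

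**Lemma 6.3.** *Let $\epsilon\in(0,1/2)$, $\lambda\ge2$, $\eta=(\epsilon/\lambda)^C$, $R\ge\eta^{-C}$ and $T(R)/2\le t\le T(R)$. With probability at least $1-\epsilon$, all geodesics from $\{0\}\times[-\lambda R,\lambda R]$ to $\{t\}\times[-\eta R,\eta R]$ pass through a common point.*

*Proof.* Put $P=C\lambda/\epsilon$, $R_1=\sqrt\eta\,R$ and $s=t-T(R_1)$. Let $f$ be the profile at time $s$ produced by one of the sources. Apply Lemma 5.1. Apply the maximal ergodic inequality to $h^+-h$ and $h-h^-$, which are monotone up to $C$.

Outside an event of probability $\epsilon/3$, after adding a constant to $f$, we get $f(y)-h_s(y)\le C+P^C|y|/\sqrt R$ for all $y$. The matching lower bound holds for $|y|\le R$. We may also assume (R1) for $h_s$ and $h_t$, and (R2), around $(t,0)$ at scale $R_1$ with $Q=P$.

Consider the problem with data $h_s$ and a free endpoint in $[-\eta R,\eta R]$ at time $t$, using centered weights. Let $\gamma$ be its optimizer. On $[s,t]$, each geodesic in the statement stays within $P^CR_1$ of the axis. Its deficit for this problem is at most
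$$w=P^C\eta^{1/5}\sqrt{R_1}.$$

Condition on $h_s$ and on $\gamma$ with its weights. Retain only the bounds $P^CR_1$ on the position of $\gamma$, and $P^C\sqrt{R_1}$ on its segment weights and on the oscillation of $\bar h_s$ in this window.

Consider stretches in the window that avoid the edges of $\gamma$, last at least $T(R_1)/2$, and end on $\gamma$ or on the boundary lines. Complete each such stretch along $\gamma$, and let $-\Gamma$ be the least resulting deficit. A barrier with $A=P^C$ forces $\Gamma\le-\sqrt{R_1}$. By Lemma 2.1, $\Gamma\ge-w$ has probability at most $P^C\eta^{1/5}\le\epsilon/3$.

Otherwise each geodesic shares an edge with $\gamma$ in both halves of $[s,t]$. By uniqueness it passes through the midpoint of $\gamma$. ∎

By Lemma 6.3 and (5.3), outside an event of negligible probability, $x\sim z$ and $p$ is within distance $LM$ of $(n,x)$.

From now on $L^{1/4}\le d\le L/M^{10}$. A family of random variables $\psi(t)\in[0,1]$ is **$d$-slow** if there are variables $\tilde\psi(t)\in[0,1]$ with two properties.

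- $\tilde\psi(t)$ does not depend on the rows within $T(dM^2)$ of $t$.
- Outside an event of probability $e^{-J^{3/2}}$, the difference $|\psi(t')-\tilde\psi(t)|$ is uniformly negligible for $|t-t'|\le T(dM^2)$.

We set $\psi(t_p)=0$ if $x\not\sim z$.

Say that $p$ is **$(A_0,d)$-separated** if the following holds for all $\sqrt d\le w\le L^{0.6}$. Every path to $z$ with deficit at most $w$ uses an edge of $\gamma_x$, and the highest row in which it does so is within $T(A_0w^3/\sqrt d)$ of $t_p$. The same is required with $x$ and $z$ exchanged.

**Lemma 6.4.** *If $\psi$ is $d$-slow, then up to a negligible error*
$$\mathbb E[\psi(t_p);\ p\text{ is }(Q,d)\text{-regular and not }(A_0,d)\text{-separated}]\le Q^CA_0^{-1/4}\,\mathbb E\psi(t_p).$$

*Proof.* It suffices to consider dyadic $w$ and paths to $z$. Let $g$ be the optimal value to $z$. For a level $\ell\in w\mathbb Z$, let $\sigma$ be the highest row in which a path to $z$ of value at least $\ell$ uses an edge of $\gamma_x$. Let $\beta$ be the part above row $\sigma$ of the best such path. Take $\gamma_x\cup\beta$ as the skeleton. Given the skeleton, the conditions that define it, together with $g\le\ell+2w$, form a convex decreasing event.

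Suppose separation fails for $w$, and choose $\ell$ with $g-2w<\ell\le g-w$. Every path with deficit at most $w$ first joins $\gamma_x$ at or below $\sigma$. Choose one with the lowest joining row $t_2$, taking $t_2=0$ if it never joins. Then $t_2\le t_p\le\sigma$. Let $t_1\ge\sigma$ be the time at which this path last leaves $\beta$.

Between $t_1$ and $t_2$ it avoids the skeleton. We have $t_1-t_2\asymp T(R)$ for a dyadic $R\ge cA_0w^3/\sqrt d$. Replacing the rest of the path by the skeleton does not lower its value, which is at least $\ell$.

Let $\Gamma$ be the best value of such a spliced path at scale $R$, minus $\ell+2w$. Then $\Gamma\le0$ under the conditioning, and failure gives $\Gamma\ge-2w$.

The path that follows $\beta$ and then $\gamma_x$ passes through $p$ and has deficit at most $2w$. By Lemma 6.1, on the times within $T(R)$ of $\sigma$ its displacement is at most $Q'R$ and its segment weights are at least $-Q'\sqrt R$. These are properties of the skeleton. Given them, a barrier with $A=CQ'$ forces $\Gamma\le-\sqrt R$. By Lemma 2.1 the conditional probability of failure is at most
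$$(Q(R/d)^\varepsilon)^C\,w/\sqrt R .\tag{6.1}$$
At most three levels satisfy $\ell\le g\le\ell+2w$. So summing over $\ell$ costs only a factor $3$.

For $R\ge dM$ we can use (5.3) in place of regularity, and the sum of (6.1) over these $R$ and all $w$ is negligible.

For $R<dM$, condition also on the rows farther than $T(dM^2)$ from $\sigma$. This fixes $\tilde\psi(\sigma)$, and (6.1) still holds. By the previous case, for each of the three levels, $\sigma$ is within $T(dM^2)$ of $t_p$ outside an event of negligible probability. So the sum over $\ell$ of $\mathbb E[\tilde\psi(\sigma);\ell\le g\le\ell+2w]$ is at most $3\mathbb E\psi(t_p)$ plus a negligible term. Summing (6.1) over $R$ and $w$ completes the proof. ∎

## 7 The bracket decouples

**Proposition 7.1.** *For every $A$ and all large $L$ there is $\kappa=\kappa(\rho,L,A)\in[c,C]$, not depending on $x,z,n$, with the following property. Let $\Phi\in[0,1]$ be a function of $h_n|_{[0,L]}$ that is $J^C/\sqrt L$-Lipschitz in the supremum norm. Then*
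$$|\mathbb E[K_{x,z}\Phi]-\kappa\,\mathbb E\Phi|\le J^{-A}.$$

The idea is to find a scale at which the two geodesics are forced through two narrow gates. Below the gates, the bracket is computed in a fresh environment that does not see $\Phi$.

Write $K^t$ for the mass of $K^t_{x,z}$. It is the integral of $\Psi_x\,d\Psi_z$ along the sweep of $h_t$, minus the integral along the second curve of Section 3. On both curves, $\Psi_x-h_n(x)$ is a maximum over paths of a correction minus the deficit. The correction is at most $C$, and depends only on the edges the path uses in rows $t$ and $t+1$.

Set $K^t=0$ if $\Psi_x$ or $\Psi_z$ drops by more than $J^C$ along these curves. This changes nothing on $\mathcal G$. It makes $K^t$ a function of the paths with deficit at most $2J^C$ and of their deficits. Crudely, $\sum_t|K^t|$ has second moment at most $L^C$, so events of probability $e^{-J^{3/2}}$ can be ignored.

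### 7.1 Hubs

Fix $Q$ and $A_0$. Constants in this subsection and the next may depend on them. We choose large constants $A_1,A_2,A_3,A_4$ and then a small $\eta$, in this order; $A_1$ is specified in Lemma 7.3. Put
$$\tau_1=T(d/A_2),\qquad\tau_2=T(A_2d),\qquad\tau_3=T(A_3d).$$
For a point $(s,u)$, the **slab** consists of the rows $(s-\tau_3,s]$. The times $s-\tau_1$ and $s-\tau_2$ cut it into a top, a middle and a bottom part. The **gates** of $x$ and $z$ are the intervals of radius $\eta d$ around $u$ and $u+d$ on line $s$. Let $\Delta(y)=\sqrt d\,(1+|y-u|/d)^{1/4}$.

The event $H(s,u)$ depends only on the rows outside the slab. It has two parts.

**(H1)** For all $y$ and $r\ge d$, the oscillation of $\bar h_{s-\tau_3}$ on $[y-r,y+r]$ is at most $CQD^\varepsilon\sqrt r$, where $D=\max\{A_3,r/d,|y-u|/d\}$.

**(H2)** At every $y$ outside the gate of $x$, the function $\bar h_{s-\tau_3}+a^x_s$ is at least $A_4\Delta(y)$ below its maximum. The same holds for $z$.

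Next come two conditions on the slab itself.

**(G1)** The bounds (R2) around $(s,u)$ hold with constant $2Q_0$ for each of the three parts, between its two end times and at its own scale. Here $Q_0$ is a large constant.

**(G2)** In the bottom part, all geodesics from within $A_3^{1+C\varepsilon}d$ of $u$ to within $A_3^{0.6}d$ of $u$ share a point. In the top part, for each gate, all geodesics from within $A_3^{0.6}d$ of $u$ to that gate share a point.

Let $\Xi$ be the least constant for which (G1) holds in the middle part. Let $g(s,u)$ be the indicator of all the other conditions in (G1) and (G2), multiplied by $\min(1,(2-\Xi/Q_0)^+)$. Let $\chi$ be a piecewise linear cutoff that equals $1$ on $[3\tau_1,\tau_2/2]$ and vanishes outside $[2\tau_1,3\tau_2/4]$.

The **canonical experiment** uses only the slab. It has flat data at time $s-\tau_3$, and endpoints $u$ and $u+d$ at time $s$.

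Choose $A_2$ so that with probability at least $0.9$ its coalescence time $t_p^{\rm can}$ has $\chi(s-t_p^{\rm can})=1$. This is possible by the localization in (R2) and by Lemma 6.3. Lemma 6.3 also gives (G2) with probability at least $0.9$, if $\varepsilon$ is small, $A_3$ is large and $\eta$ is small. Hence
$$\mathbb E[g\,\chi(s-t_p^{\rm can})]\ge1/2.$$
Define
$$\kappa_d=\frac{\mathbb E\big[g\sum_t\chi(s-t)K^{t,\rm can}\big]}{\mathbb E[g\,\chi(s-t_p^{\rm can})]} .$$
It does not depend on $(s,u)$, and $|\kappa_d|\le C$ by (3.2).

Suppose that $H(s,u)$ holds and $g>0$. By (5.1), for large $A_4$,
$$|\bar h_s(y)-\bar h_{s-\tau_3}(y)|\le A_4\Delta(y)/4\quad\text{for all }y.\tag{7.1}$$
By (H2), every path with deficit at most $2J^C$ then passes through its gate. By (H1) and (G1), such a path starts in the slab within $A_3^{1+C\varepsilon}d$ of $u$. At the times $s-\tau_2$ and $s-\tau_1$ it is within $A_3^{1/2+C\varepsilon}d$ of $u$.

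By (G2), the best completions of its middle part pass through the common points. So the nearly optimal middle parts, and their deficits, do not depend on anything outside the slab. The same reasoning applies to the canonical data. Therefore
$$K^t=K^{t,\rm can}\quad\text{and}\quad \mathbf 1(t_p=t)=\mathbf 1(t_p^{\rm can}=t)\qquad\text{whenever }\chi(s-t)>0.\tag{7.2}$$

Let $(s,u)$ range over a grid in $[\tau_3,n]\times[-L^C,L^C]$. The spatial spacing is $\eta d/10$. The time spacing is $\tau'=T(\eta'd)$, with $\eta'$ chosen in Lemma 7.3. For each $s$, (H2) holds for boundedly many $u$. So for a constant $N_0$,
$$\zeta_d(t)=N_0^{-1}\sum_{(s,u)}\mathbf 1_{H(s,u)}\,g(s,u)\,\chi(s-t)\in[0,1].$$

The family $\zeta_d$ is $d'$-slow for $d'\le d/M^3$. To see this, resample the rows within $T(d'M^2)$ of $t$. For each term that contributes, these rows lie in the middle part, so only $\Xi$ changes.

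The variable $\Xi$ is a weighted supremum of three flat solutions, divided by $\sqrt d$. Include these solutions in $\mathcal G$, for both environments. By (5.1), they change by at most $J^C\sqrt{d'M^2}$ across the resampled rows, up to a logarithmic weight in space. So $\Xi$ changes negligibly, and so does $\chi$ when $t$ moves by $T(d'M^2)$. Take $\tilde\psi(t)$ to be the average over the resampling.

The same argument shows that $\Phi$ is slow. Products of at most $J$ slow families are slow.

### 7.2 Two properties of hubs

**Lemma 7.2.** *If $\psi$ is $d$-slow, then up to a negligible error*
$$\mathbb E\sum_tK^t\psi(t)\zeta_d(t)=\kappa_d\,\mathbb E[\psi(t_p)\zeta_d(t_p)].$$

*Proof.* In the term $(s,u)$, replace $\psi$ by $\tilde\psi(s)$. The total error is negligible, since $\zeta_d\le1$ and $\mathbb E\sum_t|K^t|\le C$. The variable $\tilde\psi(s)\mathbf 1_{H(s,u)}$ is independent of the slab. Apply (7.2) and the definition of $\kappa_d$. ∎

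**Lemma 7.3.** *There is $c_*=c_*(Q,A_0)>0$ such that for $d$-slow $\psi$, up to a negligible error,*
$$\mathbb E[\psi(t_p)\zeta_d(t_p)]\ge c_*\,\mathbb E[\psi(t_p);\ p\text{ is }(Q,d)\text{-regular and }(A_0,d)\text{-separated}].$$

*Proof.* As in Lemma 7.2, the left side is at least $(2N_0)^{-1}\sum_{(s,u)}\mathbb E[\tilde\psi(s);H(s,u)]$, up to a negligible error. We will choose one $(s,u)$ in terms of the two geodesics. Assume $\mathcal G$, and let $p$ be regular and separated.

**Step 1: Locating the gates.** Let $s_0\ge t_p$ be the highest time with $\gamma_z(s_0)-\gamma_x(s_0)\le d$. Let $D\ge1$ be the least number such that $\gamma_x(s_0)$ is within distance $Dd$ of $p$. The best path to $z$ through $\gamma_x(s_0)$ has deficit at most the increment of $a^z-a^x$ between the two geodesics. By (5.2) and (R1), this is at most $3QD^\varepsilon\sqrt d$.

Separation now gives $s_0-t_p\le T(CA_0Q^3D^{3\varepsilon}d)$, and Lemma 6.1 gives $D\le CD^{1/2}$. So $D\le A_1$ for a constant $A_1$. We take $A_3\ge CA_1$.

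Let $s$ be the first grid time above $s_0$, and $u$ the grid position nearest to $\gamma_x(s)$. Regularity gives (H1). By (5.1) it also gives (7.1), if $A_4$ is large.

**Step 2: Distant competitors.** Suppose that a path through $(s,y)$ has deficit at most $w=2A_4\Delta(y)$. If $w\le L^{0.6}$, separation and Lemma 6.1 give
$$|y-u|\le Cd\,(w^2/d)^{3/2+C\varepsilon}.$$
Since $w^2/d$ grows like $|y-u|^{1/2}$, this forces $|y-u|\le A_5d$ for a constant $A_5$. The case $w>L^{0.6}$ is excluded by (5.3).

Let $w_*$ be the maximum of $2A_4\Delta$ on $|y-u|\le A_5d$, and put $\tau_4=2T(A_0w_*^3/\sqrt d)$. Call the rows $(s,s+\tau_4]$ the **upper slab**. By Lemma 6.1 and regularity, there are constants $A_6,A_7$ and $\eta'$ for which the following hold.

(a) On $[t_p,s+\tau_4]$ both geodesics stay within $A_6d$ of $u$, and their segments have $|W|\le A_6\sqrt d$. They move by at most $\eta d/10$ in time $\tau'$; this follows from (R2) at scale $\eta'd$. They are more than $d$ apart from time $s$ on. At time $s$ they are within $\eta d/2$ of the centers of their gates.

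(b) (H1) and (7.1) hold. Within $A_6d$ of $u$, the profiles $\bar h_s$, $a^x_{s+\tau_4}$ and $a^z_{s+\tau_4}$ exceed their values on the corresponding geodesics by at most $A_7\sqrt d$.

(c) Paths through $(s,y)$ with $|y-u|>A_5d$ have deficit at least $2A_4\Delta(y)$. A path with deficit at most $w_*$ is within $A_6d$ of $u$ at time $s+\tau_4$. It uses no edge of the other geodesic above time $s+\tau_4/2$.

Condition on the two geodesics with their weights, and on the rows outside the upper slab. This determines (a), (b) and $\tilde\psi(s)$. The conditioning and (c) are decreasing events in the remaining weights. By Harris's inequality, we may add the barrier of Lemma 6.2 in the upper slab, with $r=d$ and a large constant $A$, at the cost of a constant factor.

**Step 3: Nearby competitors.** Suppose that a path to $x$ with deficit at most $w_*$ visits $(s,y)$, where $y$ is outside the gate and $|y-u|\le A_5d$. Follow it down from its lowest edge of $\gamma_x$ in the upper slab, or from time $s+\tau_4$ if there is none. Stop when it first uses an edge of $\gamma_z$ or reaches $(s,y)$.

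This stretch avoids the skeleton. By (a) and (c), it lasts at least $\tau'$ or has displacement at least $\eta d/4$. So its weight is at most $-A\sqrt d$. By (a) and (b), the rest of the path exceeds the optimal value by at most $C(A_6+A_7)\sqrt d$. For large $A$ this is a contradiction. The same argument applies to $z$.

Thus all paths through $(s,y)$ outside the gate have deficit at least $2A_4\Delta(y)$. Together with (7.1) this gives (H2). ∎

### 7.3 Proof of Proposition 7.1

Fix a small $\epsilon>0$. Take $Q$ from Lemma 5.3, and $A_0$ with $Q^CA_0^{-1/4}\le\epsilon$. Consider the windows $[j_0-2N,j_0-N]$ for $N=4^k\sqrt J\le cJ$. There are at least $(\log J)/4$ of them.

In each window take a median of the numbers $\kappa_{d_j}$. Let $\kappa$ be a median of these medians. In at least half of the windows, at least half of the indices satisfy $\kappa_{d_j}\le\kappa$. Call these windows and indices **low**.

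We choose a deterministic decreasing sequence of scales $d^{(1)},d^{(2)},\dots$ with low indices and successive ratios at least $M^3$. Put
$$\psi_i=\prod_{l\le i}(1-\zeta_{d^{(l)}}),\qquad q_i=\mathbb E\psi_i(t_p).$$
Each $\psi_{i-1}$ is $d^{(i)}$-slow. Negligible errors are omitted in the rest of the proof.

Suppose that we enter a low window with current product $\psi$ and mass $q$. By Lemma 5.3, for all but a quarter of its indices,
$$\mathbb E[\psi(t_p);\ p\text{ is not }(Q,d_j)\text{-regular}]\le4\epsilon q .$$
So at least $N/4$ low indices have this property. Since $N\ge\sqrt J$ and $\log M=J^{1/4}$, we can choose any fixed number of them with the required ratios. For each chosen scale, Lemmas 6.4 and 7.3 give
$$q_{i-1}-q_i\ge c_*(q_{i-1}-5\epsilon q).$$
After boundedly many steps the mass is at most $6\epsilon q$. After all the low windows, the final mass $q_f$ is at most $(6\epsilon)^{(\log J)/8}$. For small $\epsilon$ this is less than $J^{-A-1}$.

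Now insert $1=\psi_f+\sum_i\psi_{i-1}\zeta_{d^{(i)}}$ into $\mathbb E\sum_tK^t\Phi$. The term with $\psi_f$ is $O(q_f)$, by (3.2) applied with $\tilde\psi_f(t)$. By Lemma 7.2,
$$\mathbb E[K_{x,z}\Phi]=\sum_i\kappa_{d^{(i)}}\,\mathbb E\big[\Phi\,\psi_{i-1}(t_p)\,\zeta_{d^{(i)}}(t_p)\big]+O(q_f)\le\kappa\,\mathbb E\Phi+J^{-A}.$$
Using the indices with $\kappa_{d_j}\ge\kappa$ instead gives the opposite inequality. Taking $\Phi=1$, Proposition 3.2 and (3.2) show that $\kappa\in[c,C]$. ∎

## 8 Brownian profiles and curvature

Put $\sigma^2=2\kappa(\rho,L,A)$, and let $\mathbf B$ be a standard Brownian motion.

**Proposition 8.1.** *For every $A'$, if $A$ is large enough, the following holds for all large $L$. Let $|\theta-\rho|\le L^{-1/2}$ and $n\in[L^{C_0},L^{2C_0}]$. Let $\Theta$ be a function of profiles on $\{0,\dots,L\}$ that is $1$-Lipschitz in the supremum norm. Then*
$$\big|\mathbb E\Theta(\bar h_n^\theta-\bar h^\theta_n(0))-\mathbb E\Theta(\sigma\mathbf B)\big|\le\sqrt L\,J^{-A'}.$$

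*Proof.* First let $\theta=\rho$. Let $m$ be a power of $J$, put $l=L/m$ and $z_i=il$, and set
$$X_i=l^{-1/2}(\bar h_n(z_i)-\bar h_n(z_{i-1})).$$
Let $F$ be a function of $X$ that is bounded in $C^2$. Sum (3.1) over $z_{i-1}<x<z_i$. The points $x$ within $L/M$ of some $z_j$ contribute negligibly, by (3.2).

On $\mathcal G$ the measures $K^s$ are supported within $J^C$ of $h_n$. So Proposition 7.1 lets us replace each term $\mathbb E\int\partial_{z_j}F\,dK$ by $\kappa\,\mathbb E\partial_{z_j}F$. The sum over $j$ telescopes:
$$\sum_j\operatorname{sgn}(z_j-x)\,\partial_{z_j}F=2l^{-1/2}\,\partial F/\partial X_i .$$
Hence
$$\mathbb E[X_iF(X)]=\sigma^2\,\mathbb E[\partial_iF(X)]+O(mJ^{-A}).$$
Let $Z$ be a standard Gaussian vector. Interpolating along $\sqrt u\,X+\sqrt{1-u}\,\sigma Z$ gives $|\mathbb EF(X)-\mathbb EF(\sigma Z)|\le Cm^2J^{-A}$ whenever $F$ has bounded derivatives of orders $1$ to $3$.

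Replace the profile by its linear interpolation between the $z_i$. By Corollary 3.3 this costs $C\sqrt{l\log m}$. Then convolve $\Theta$, as a function of $X$, with a Gaussian of variance $\epsilon^2$. This costs $C\epsilon\sqrt L$, and makes its first three derivatives $O(\epsilon^{-2}\sqrt l)$. Choosing $m$ and $1/\epsilon$ to be large powers of $J$, and then $A$ large, proves the claim for $\theta=\rho$.

For other $\theta$ it remains to compare the values of $\kappa$. Let $L'=L/\sqrt M$. By (3.1) with linear $F$, the variance of the increment over $[0,L']$ is $2\kappa L'+O(L'J^{-A})$, for each of the two slopes. By Lemma 2.2, the two centered increments differ by at most $2L'/\sqrt L+C$ in $L^1$. With Corollary 3.3, this gives $\kappa(\theta,L,A)=\kappa(\rho,L,A)+O(J^{-A})$. ∎

*Proof of Theorem 1.1.* Use unsheared positions. Let $\delta=L^{-1/2}$ and $t=T(L/J^3)$. Let $[y_0,y_0+L]$ be the interval centered at $t\Lambda'(\rho)$. Define
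$$\varphi(\theta)=\mathbb E\max_{y_0\le y\le y_0+L}\big[\theta y+\sigma\mathbf B(y-y_0)+G(0,y;t,0)\big],$$
with $\mathbf B$ independent of $G$.

Let $|\theta-\rho|\le\delta$. By (4.1) and Corollary 3.3, the geodesic of $h^\theta$ to $(n+t,0)$ crosses line $n$ inside this interval, outside an event of probability $e^{-J^2}$. So Proposition 8.1 gives
$$\mathbb Eh^\theta_{n+t}(0)-\mathbb Eh^\theta_n(0)=\varphi(\theta)+O(\sqrt LJ^{-A'}).$$
Average over $n\in(L^{C_0},2L^{C_0}]$. By Lemma 4.1, the left side averages to $t\Lambda(\theta)+O(1)$, if $C_0$ is large. Thus
$$|t\Lambda(\theta)-\varphi(\theta)|\le C\sqrt L\,J^{-A'}\qquad(|\theta-\rho|\le\delta).\tag{8.1}$$

Split $\mathbf B$ into a bridge and a linear part. This shows that $\varphi''$ is the convolution of a positive measure of mass at most $L$ with the Gaussian density of standard deviation $\sigma\delta$. Hence
$$0\le\varphi''\le CL^{3/2},\qquad|\varphi'''|\le CL^2,$$
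and $\varphi''(\theta)\exp\big((\theta-\rho)^2/(2\sigma^2\delta^2)\big)$ is log-convex.

By doubling,
$$t\,[\Lambda(\rho+\delta)+\Lambda(\rho-\delta)-2\Lambda(\rho)]\ge c\sqrt L\,\frac{t}{T(L)}\ge\sqrt L\,J^{-C_1},$$
where $C_1$ does not depend on $A'$. For large $A'$, (8.1) gives a slope $\theta$ within $\delta$ of $\rho$ with $\varphi''(\theta)\ge cL^{3/2}J^{-C_1}$. Log-convexity gives $\varphi''(\theta)^2\le C\varphi''(\rho)\,\varphi''(2\theta-\rho)$. Therefore
$$\varphi''(\rho)\ge cL^{3/2}J^{-2C_1}.$$

Write $\lambda(\rho,\eta)=\eta^{-2}[\Lambda(\rho+\eta)+\Lambda(\rho-\eta)-2\Lambda(\rho)]$, and let $\eta_0=\delta J^{-2C_1-2}$. By (8.1) and the bound on $\varphi'''$, for large $A'$,
$$t\lambda(\rho,\eta)=\varphi''(\rho)\,(1+O(J^{-2}))\qquad(\eta_0/4\le\eta\le\eta_0).$$
So for all small $\eta$, uniformly in $\rho$,
$$|\log\lambda(\rho,\eta)-\log\lambda(\rho,\eta/2)|\le C/\log^2(1/\eta).$$
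This is summable over dyadic $\eta$. Hence $\lambda(\cdot,2^{-k})$ converges uniformly to a positive continuous function. It also converges to $\Lambda''$ as a distribution. ∎

*Proof of Theorem 1.2.* By Theorem 1.1, $T(r)\asymp r^{3/2}$. Let $t=T(r)$. The upper tail follows from $G_t+\theta\lfloor tv\rfloor\le h_t^\theta(0)$ and Lemma 4.1.

For the lower tail, let $P\le r^c$. Outside an event of probability $Ce^{-P^c}$, the flat exit point is within $Pr$ of $tv$. By the time-reversed Lemma 5.1 and Corollary 3.3, moving the starting point from there to $tv$ changes the centered weight by at most $P^C\sqrt r$. This proves the tail bound for $u\le r^c$. It extends to all $u$, with a smaller $c$, because $G_t\ge-Ct$. The upper bound on the variance follows.

For each fixed $A$, Lemma 6.2 gives $\mathbb P(G_t\le t\ell(v)-A\sqrt r)\ge c(A)$ for large $t$. The median of $G_t$ is within $C\sqrt r$ of $t\ell(v)$. Taking $A$ large gives the lower bound on the variance. ∎

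*Proof of Theorem 1.3.* Apply Proposition 7.1 with $\Phi=1$ to a triple $(x,z,n)$ that is admissible for two values of $L$ within a factor $2$. The two values of $\kappa$ differ by $O(J^{-A})$. So $2\kappa$ converges to some $\sigma(\theta)^2>0$. Proposition 8.1 then proves the theorem for $n=L^{C_0}$, and spatial stationarity extends it to any compact interval.

For general $n$, let the solutions at times $n$ and $L^{C_0}$ share their last $T(R)$ rows, where $R/L\to\infty$. Apply Lemma 5.1 with $P\to\infty$ slowly. The increments of both solutions lie between those of $h^-$ and $h^+$, up to $C$. Over a distance $O(L)$, the increments of $h^+$ and $h^-$ differ by $O(P^CL/\sqrt R)=o(\sqrt L)$ in mean. ∎

## 9 Open questions

The bracket is bounded for every $B$, but we can determine the sign of its mean only when crossings are rare.

**Question 9.1.** Is the mean bracket bounded below for every $B\ge0$? Is it bounded below for last passage percolation on a slab $\mathbb Z^2\times\{1,\dots,k\}$?

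**Conjecture 9.2.** For $B\ge B_0$, the passage times converge to the directed landscape, with the normalization determined by $\Lambda''$ and $\sigma^2$.

**Question 9.3.** Is $\Lambda$ infinitely differentiable?
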